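\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\dl}[1]{\ensuremath{\mathcal{#1}}}
\newcommand{\mn}[1]{\mathsf{#1}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ii}{\mathcal{I}}
\newcommand{\Jj}{\mathcal{J}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\ISA}{\sqsubseteq}
\newcommand{\Ack}{\textsc{Ack}}
\newcommand{\vw}{\mn{view}}
\newcommand{\inst}[1]{\langle #1\rangle}
\newcommand{\apart}{\mathrel{\#}}
\newcommand{\focus}[4]{\mn{FOCUS}(\mn{T}{:}\,#1,\ \mn{C}{:}\,#2,\ \mn{F}{:}\,#3,\ \mn{D}{:}\,#4)}
\newcommand{\problem}[3]{\begin{center}\begin{tabular}{|r p{11.5cm}|}\hline
\multicolumn{2}{|l|}{\rule{0pt}{2.6ex}#1}\\[1ex]
\textit{Input:} & #2\\[.5ex] \textit{Question:} & #3\\[.5ex]\hline\end{tabular}\end{center}}

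\title{Ontology Focusing with Nominals, Inverses, and Counting\\ is Ackermann-Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ontology focusing derives the specification of a knowledge-enriched database from an ontology. Recognizing focusing solutions is known to be \textsc{2ExpTime}-complete for the description logic \dl{ALCHOI}. We settle the problem for every logic between \dl{ALCOIF} and \dl{ALCHOIQ}. With closed predicates and determined conjunctive queries it is Ackermann-complete. It becomes undecidable if predicates may be fixed, or if conjunctive queries may be closed. To obtain this, we determine the complexity of conjunctive query entailment in these logics. It is Ackermann-complete over arbitrary models, over finite models, and over models in which selected predicates are finite. In all three cases it is \textsc{coNP}-complete in data complexity. Previously, entailment over arbitrary models was known to be decidable and \textsc{coN2ExpTime}-hard, with no upper bound. To our knowledge, decidability of the other two variants was open.
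\end{abstract}

\section{Introduction}

An ontology usually describes far more than one application needs, and it treats all data as incomplete. \emph{Focusing}, proposed by Gogacz et al.~\cite{focusing}, turns an ontology into the specification of a database. The designer picks a schema, declares some queries closed or fixed, and demands that some other queries be determined. The basic computational task is to recognize when such a configuration is correct. By \cite[Theorem~2]{focusing}, this task is \textsc{2ExpTime}-complete for the description logic (DL) \dl{ALCHOI}, in particular when predicates may be closed and conjunctive queries (CQs) are to be determined.

That logic cannot express keys or cardinality constraints, on which most database designs rely. The main logic of \cite{focusing} is its extension \dl{ALCHOIF} with functional roles, but the results obtained there for \dl{ALCHOIF} do not cover recognition. Two obstacles stand in the way.
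\begin{description}
\item[Implicit constants.] Nominals, inverses and counting can make unboundedly many unnamed elements behave like constants. As a result, the complexity of CQ entailment in these logics has been open. It is decidable \cite{RG}, by a proof that gives no bound, and \textsc{coN2ExpTime}-hard \cite{GKL}.
\item[Partial finiteness.] Closed predicates are stored, so they are finite, while the other predicates need not be. One must therefore decide a \emph{mixed} form of entailment. It subsumes finite entailment, which to our knowledge was not known to be decidable even for \dl{ALCOIF}.
\end{description}

We overcome both obstacles. Our main result is that recognizing focusing solutions with closed predicates and determined CQs is complete for Ackermannian time, for every DL between \dl{ALCOIF} and \dl{ALCHOIQ}. The range of this result is sharp: allowing fixed predicates or closed CQs leads to undecidability. The proof shows that unrestricted, finite and mixed CQ entailment are all Ackermann-complete for these logics. In particular, CQ entailment in OWL~DL, which contains \dl{ALCOIF}, has no primitive recursive algorithm. The data complexity nevertheless stays in \textsc{coNP} for \dl{ALCHOIQ}.

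\section{General Framework}

We recall the notions of \cite{focusing} that we need, and the complexity class in which our results are stated.

\subsection{What is to be recognized?}

An \emph{instance} is a set of atoms over a countably infinite set of constants. A \emph{database} is a finite instance. We write $q(\Jj)$ for the set of answers to a query $q$ in $\Jj$. A model of $(\Oo,\Ii)$ is a model of the ontology $\Oo$ that contains $\Ii$.

A \emph{configuration} $\Ff=(\Sigma,Q_{\mn{CL}},Q_{\mn{FIX}},Q_{\mn{DET}})$ consists of a signature and of finite sets of \emph{closed}, \emph{fixed} and \emph{determined} queries. For a database $\Ii$ over $\Sigma$, let $\mn{CL}(\Ii)$ be the set of models $\Jj$ of $(\Oo,\Ii)$ with $q(\Jj)=q(\Ii)$ for all closed $q$. Let $\mn{MOD}(\Ii)$ consist of those $\Jj\in\mn{CL}(\Ii)$ in which each fixed query returns only the tuples that it returns in all models of $\Oo$.

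\begin{definition}[Focusing \cite{focusing}]\label{def:focus}
$\Ff$ is a \emph{focusing solution} for $\Oo$ if every database $\Ii$ over $\Sigma$ satisfies:
\begin{enumerate}
\item $\mn{CL}(\Ii)\neq\emptyset$ implies $\mn{MOD}(\Ii)\neq\emptyset$;
\item each determined query has the same answers in all members of $\mn{MOD}(\Ii)$.
\end{enumerate}
\end{definition}

\problem{$\focus{\mathcal L}{\mathcal L_1}{\mathcal L_2}{\mathcal L_3}$}
{An $\mathcal L$ ontology $\Oo$ and a configuration $\Ff$ whose closed, fixed and determined queries come from $\mathcal L_1$, $\mathcal L_2$ and $\mathcal L_3$, respectively.}
{Is $\Ff$ a focusing solution for $\Oo$?}

\subsection{What is Ackermannian time?}

Let $F_0(x)=x+1$, $F_{j+1}(x)=F_j^{\,x+1}(x)$ and $F_\omega(x)=F_{x+1}(x)$, where superscripts denote iteration. For $x\ge1$, the value $F_j(x)$ increases with both $j$ and $x$. The class \Ack{} consists of the problems decidable in time $F_\omega(p(\cdot))$ for some primitive recursive $p$. Hardness refers to primitive recursive reductions.

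We use the following facts from \cite{Schmitz}. The class is closed under complement and under primitive recursive Turing reductions. It does not change if time is replaced by nondeterministic time or by space. If $e$ is elementary and $p$ is primitive recursive, then $e(F_\omega(p(x)))\le F_\omega(p'(x))$ for some primitive recursive $p'$. No \Ack-hard problem is primitive recursive.

\section{Concrete Problems}

\subsection{Ontology and Query Languages}

A \emph{role} is a role name $r$ or its inverse $r^-$; an atom $r^-(a,b)$ stands for $r(b,a)$. Concepts of \dl{ALCHOIQ} are built from concept names, nominals $\{c\}$, $\top$ and $\bot$ using Boolean connectives and $\exists r.C$, $\forall r.C$, ${\le}k\,r.C$, ${\ge}k\,r.C$, with $k$ in binary. An ontology is a finite set of concept inclusions and role inclusions. In \dl{ALCHOIF}, counting occurs only in the axioms $\top\ISA{\le}1\,r.\top$, written $\mn{func}(r)$. Dropping \dl{H}, \dl{O}, \dl{I} or \dl{F} from the name disallows role inclusions, nominals, inverses or functionality.

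Concepts are evaluated over the active domain, which must contain the constants used in nominals. An unused concept name can pad the active domain, so we treat instances as ordinary interpretations with standard names.

We write $\mathcal{CQ}$ for the class of CQs, $\mathcal{AQ}$ for the queries $A(x)$ and $r(x,y)$, and $\mathcal{IQ}$ for the queries $A(x)$. Atomic queries are identified with predicates. A UCQ is a union of CQs. Queries contain no constants, as these can be simulated with nominals.

\subsection{Recognizing focusing solutions}\label{sec:recognition}

As in \cite{focusing}, the second condition of Definition~\ref{def:focus} leads to the following problem.

\problem{$\mn{MIXED\mbox{-}OMQA}$}
{An ontology $\Oo$, a finite signature $\Sigma$, a database $\Dd$, a Boolean UCQ $Q$.}
{Does $Q$ hold in all models of $(\Oo,\Dd)$ in which every predicate of $\Sigma$ is finite?}

A model witnessing a negative answer is a \emph{countermodel}. Unrestricted entailment is the case $\Sigma=\emptyset$. Finite entailment is the case where $\Oo$ contains $\top\ISA A$ for some $A\in\Sigma$.

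\begin{theorem}\label{thm:omqa}
Let $\mathcal L$ be a DL with $\dl{ALCOIF}\subseteq\mathcal L\subseteq\dl{ALCHOIQ}$. Mixed, finite and unrestricted entailment of CQs, and of UCQs, under $\mathcal L$ ontologies are \Ack-complete in combined complexity and \textsc{coNP}-complete in data complexity.
\end{theorem}

The upper bounds are proved in Section~\ref{sec:upper} and \Ack-hardness in Section~\ref{sec:lower}. Hardness for \textsc{coNP} holds already for instance queries in \dl{ALC} \cite{Schaerf}, where the three semantics coincide. We first derive the result on focusing.

\begin{theorem}\label{thm:focus}
Let $\mathcal L$ be a DL with $\dl{ALCOIF}\subseteq\mathcal L\subseteq\dl{ALCHOIQ}$. The problems
\[\focus{\mathcal L}{\mathcal{AQ}}{\emptyset}{\mathcal{CQ}},\qquad \focus{\mathcal L}{\emptyset}{\emptyset}{\mathcal{CQ}}\]
are \Ack-complete. The following problems are undecidable:
\[\focus{\dl{ALCF}}{\mathcal{IQ}}{\mathcal{IQ}}{\emptyset},\qquad \focus{\dl{ALCOI}}{\mathcal{CQ}}{\emptyset}{\mathcal{IQ}}.\]
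\end{theorem}

\begin{proof}
For the upper bound, let $\Gamma$ be the set of closed predicates. Without fixed queries, condition (1) always holds. Condition (2) fails iff there are a determined query $q$ and models $\Jj_1,\Jj_2$ of $\Oo$ such that $q(\Jj_1)\not\subseteq q(\Jj_2)$, each predicate of $\Gamma$ has the same finite extension in both models, and the predicates of $\Gamma\setminus\Sigma$ are empty. For the `if' direction, take the common $\Gamma$-atoms as the database.

Following \cite{focusing}, we put both models into one. For $i=1,2$, obtain $\Oo_i$ and $q_i$ from $\Oo$ and $q$ by giving the index $i$ to all predicates outside $\Gamma$. Take a fresh concept name $\Delta_i$ and replace each concept inclusion $C\ISA C'$ of $\Oo_i$ by $\Delta_i\sqcap C\ISA C'$. Add axioms confining to $\Delta_i$ the nominals of $\Oo$ and all predicates of $\Oo_i$, $q_i$ and $\Gamma$. Let $\Oo^*$ be the union of the two ontologies, with axioms making the predicates of $\Gamma\setminus\Sigma$ empty. The models of $\Oo^*$ with $\Gamma$ finite encode exactly the pairs $\Jj_1,\Jj_2$ that agree on $\Gamma$ as above.

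Up to renaming constants that do not occur in $\Oo$, there are exponentially many candidates $\pi$ for a match of $q$ in $\Jj_1$. Let $\Dd_\pi$ be the image of $q_1$ under $\pi$. Let $q_\pi$ be the Boolean CQ stating that $q_2$ returns the $\pi$-image of the answer variables. Condition (2) holds iff $(\Oo^*,\Gamma,\Dd_\pi,q_\pi)$ is a positive instance of $\mn{MIXED\mbox{-}OMQA}$ for all $q$ and $\pi$. By Theorem~\ref{thm:omqa}, this can be tested in \Ack.

For the lower bound, take $\Oo$ and $q$ from Proposition~\ref{prop:hard} below. Every model of $\Oo$ extends to a model satisfying $q$. Hence $(\emptyset,\emptyset,\emptyset,\{q\})$ is a focusing solution for $\Oo$ iff $\Oo$ entails $q$.

The undecidability claims follow by reductions from tiling, given in Appendix~\ref{app:undec}.
\end{proof}

\subsection{Mixed entailment: the upper bound}\label{sec:upper}

Fix an input $(\Oo,\Sigma,\Dd,Q)$. A \emph{simple concept} is a concept name, a nominal, $\top$ or $\bot$. Using fresh concept names, we may assume that each axiom is a Boolean inclusion over simple concepts, a role inclusion, or of the form $A\ISA{\le}k\,r.B$ or $A\ISA{\ge}k\,r.B$ with $A,B$ simple.

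We replace each axiom of the last form by $A\ISA\exists r_i.B$ and $r_i\ISA r$, for fresh $r_1,\dots,r_k$, and add to $Q$ the disjuncts $\exists x,y\;r_i(x,y)\wedge r_j(x,y)$ for $i\neq j$. We replace each role in $\Sigma$ by a fresh concept name containing its domain and range. Finally, we assume that $\Oo$ mentions all predicates of $\Sigma$, $\Dd$ and $Q$, and that $\Dd$ is closed under the role inclusions. These steps take exponential time, and polynomial time if $\Oo$, $\Sigma$ and $Q$ are fixed.

Let $n\ge1$ bound the number of variables in each disjunct of $Q$. Let $m$ be the number of existential axioms plus the sum of the bounds in the at-most axioms.

\subsubsection*{Port graphs and certificates}

A \emph{type} is a set of simple concepts of $\Oo$ that contains $\top$, omits $\bot$, and satisfies the Boolean axioms. For a set $R$ of roles, let $R^-=\{r^-\mid r\in R\}$. For types $T,T'$, the triple $(T,R,T')$ is \emph{counted} if $\Oo$ has an axiom $A\ISA{\le}k\,r.B$ with $A\in T$, $r\in R$ and $B\in T'$.

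\begin{definition}[Tiles]
A \emph{tile} consists of a type $T=T_0$, a set of roles $R_0=R_0^-$, and at most $m$ \emph{ports} $i=1,2,\dots$. Port $i$ has a set of roles $R_i$ and a neighbour type $T_i$. It is declared to be either a \emph{pointer}, or a \emph{link} with a \emph{return port} $j\le m$ and a sign $+$ or $-$. All $R_i$ and $R_i^-$ are closed under the role inclusions, and:
\begin{enumerate}
\item[(T1)] if $A\ISA\exists r.B$ is in $\Oo$ and $A\in T$, then some $i\ge0$ has $r\in R_i$ and $B\in T_i$;
\item[(T2)] if $A\ISA{\le}k\,r.B$ is in $\Oo$ and $A\in T$, then at most $k$ indices $i\ge0$ have $r\in R_i$ and $B\in T_i$;
\item[(T3)] if port $i$ is a pointer, then $(T_i,R_i^-,T)$ is not counted.
\end{enumerate}
\end{definition}

Intuitively, a link matters to both of its ends. A pointer matters only to its source, so an element can receive any number of pointers.

\begin{definition}[Port graphs]
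A \emph{port graph} $G$ is a set of constants, called vertices, each with a tile, in which each port $i$ of a vertex $v$ leads to a vertex $v\cdot i$. Writing $T,R_i,T_i$ for the data in the tile of $v$, we require:
\begin{enumerate}
\item[(G1)] the type of $v\cdot i$ is $T_i$;
\item[(G2)] if $i$ is a link with return port $j$, then port $j$ of $v\cdot i$ is a link with return port $i$, the opposite sign, role set $R_i^-$ and neighbour type $T$;
\item[(G3)] for each nominal $\{c\}$ of $\Oo$, the constant $c$ is a vertex, and the only one with $\{c\}$ in its type.
\end{enumerate}
The link in (G2) is \emph{mutual} if $v\cdot i\cdot j=v$. The instance $\inst{G}$ consists of the atoms $A(v)$ for concept names $A\in T$, $r(v,v)$ for $r\in R_0$, and $r(v,v\cdot i)$ for $r\in R_i$.
\end{definition}

An atom $r(a,b)$, where $a,b$ are vertices of types $T,T'$, is \emph{idle} if neither $(T,\{r\},T')$ nor $(T',\{r^-\},T)$ is counted. We say that $G$ \emph{supports} $\Dd$ if all constants of $\Dd$ are vertices, and each atom of $\Dd$ is in $\inst G$ or is an idle role atom.

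\begin{lemma}\label{lem:ports}
(a) If $G$ supports $\Dd$ and all its links are mutual, then $\inst G\cup\Dd$ is a model of $\Oo$.
(b) For each model $\Mm$ of $(\Oo,\Dd)$ there is such a $G$, with the same elements and types as $\Mm$, and with $\inst G\subseteq\Mm$.
\end{lemma}

\begin{definition}[Certificates]
A \emph{certificate} is a finite port graph $G$ that supports $\Dd$ and satisfies $\inst G\cup\Dd\not\models Q$, with its vertices split into \emph{hard} and \emph{soft} ones so that:
\begin{enumerate}
\item[(C1)] no soft vertex occurs in $\Dd$, or has a nominal or a concept from $\Sigma$ in its type;
\item[(C2)] links of soft vertices lead to soft vertices, and links between hard vertices are mutual.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:sound}
If there is a certificate, there is a countermodel.
\end{lemma}

Both lemmas are routine; the proofs are in Appendix~\ref{app:upper}. The substance lies in the converse.

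\begin{proposition}\label{prop:small}
There are elementary functions $e$ and $p$ such that, if there is a countermodel, then there is a certificate with at most $\big(e(\kappa)\cdot(|\Dd|+1)\big)^{O(n)}$ vertices, where $\kappa=F_\omega(p(|\Oo|+|Q|))$.
\end{proposition}

This gives the upper bounds of Theorem~\ref{thm:omqa}: guess a certificate of this size and check it. The running time is elementary in $\kappa+|\Dd|$, and polynomial in $|\Dd|$ for fixed $\Oo$ and $Q$. For finite entailment, (C1) excludes soft vertices, so the certificate is itself a countermodel of Ackermannian size.

The rest of this subsection proves Proposition~\ref{prop:small}. Fix a countermodel $\Mm$, and regard it also as the port graph given by Lemma~\ref{lem:ports}(b).

\subsubsection*{Choosing the kings}

Let $K$ be a finite set of elements of $\Mm$, called \emph{kings}. The \emph{view} $\vw(v)$ of an element $v$ is a function on the words $w\in\{1,\dots,m\}^{\le n}$ for which $v\cdot w$ is defined. At $w$ it records the tile of $v\cdot w$. If $v\cdot w\in K$, it also records this king, as a \emph{mark}. For a view $t$, let $t|_j$ be its restriction to words of length at most $j$, and let $t/i$ be the function $w\mapsto t(iw)$.

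We write $t\le t'$ if $t$ and $t'$ have the same domain and the same tiles, and every mark of $t$ occurs in $t'$ at the same word. This order is preserved by both operations.

Let $d=|\{1,\dots,m\}^{\le n}|$. Let $s$, elementary in $|\Oo|+|Q|$, bound $d$, $n$, $m$ and the numbers of tiles and of nominals. Put $\|K\|=\max(|K|,s)$. There are at most $\tau(\|K\|)$ views, where $\tau(x)=(x+1)^{2x}$. Let
\[f(x)=x\cdot(1+\tau(x))^{\tau(x)}.\]

One cannot in general choose a small $K$ so that the view of every non-king is frequent, because crowning an element gives rare views to its neighbours. The key observation is that it suffices to have a frequent view \emph{below} each view, and that this can be achieved.

\begin{lemma}\label{lem:kings}
There is a set $K$ containing the constants of $\Oo$, with $\|K\|\le F_{c+2d+2}(s)$ for an absolute constant $c$, such that for each $v\notin K$ some $t\le\vw(v)$ is the view of more than $f(\|K\|)$ elements.
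\end{lemma}

\begin{proof}
Start with the constants of $\Oo$. Let $\mn{Min}(K)$ be the set of $\le$-minimal views among the views of non-kings. If each of them belongs to more than $f(\|K\|)$ elements, stop. Otherwise pick $t_0\in\mn{Min}(K)$ that does not, and obtain $K'$ by adding to $K$ all elements with view $t_0$.

The \emph{rank} of $K$ is $(a_0,\dots,a_d)$, where $a_j$ is the number of views in $\mn{Min}(K)$ with exactly $j$ marks. We claim that each step decreases the rank lexicographically. Enlarging $K$ only adds marks, so each $t'\in\mn{Min}(K')$ lies above some $t\in\mn{Min}(K)$. If $t'\notin\mn{Min}(K)$, then $t$ has fewer marks than $t'$, and $t\notin\mn{Min}(K')$ because this set is an antichain. Moreover, $t_0\notin\mn{Min}(K')$: an element outside $K'$ with new view $t_0$ would, by minimality, have had the old view $t_0$. So some view disappears, and each new view has more marks than some view that disappears. This proves the claim.

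It remains to bound the growth. Let $g(x)=x+f(x)$. Then $\|K'\|\le g(\|K\|)$ and $a_j\le g(\|K\|)$. As $g$ is elementary, there is $c$ with $g(x)\le F_c(x)$ for all $x\ge1$. A \emph{$j$-run} is a sequence of consecutive steps of which none, except possibly the last, changes $a_0,\dots,a_{d-j}$. We show that a $j$-run that starts with $\|K\|\le x$ ends with $\|K\|\le F_{c+2j}(x)$.

A $0$-run has a single step. In a $(j+1)$-run, the steps before the last can only decrease $a_{d-j}$, which starts at a value at most $g(x)$. So the run splits into at most $g(x)+1$ many $j$-runs, and ends with
\[\|K\|\le F_{c+2j}^{\,g(x)+1}(x)\le F_{c+2j+1}(g(x))\le F^{\,2}_{c+2j+1}(x)\le F_{c+2j+2}(x).\]
The whole process is a $(d+1)$-run.
\end{proof}

Fix such a $K$. Note that $\|K\|\le\kappa$ for a suitable $p$, independently of $\Dd$. Write $\tau=\tau(\|K\|)$ and $\beta=(1+\tau)^\tau$.

\subsubsection*{Building blocks}

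A view is \emph{finite} or \emph{infinite} according to the number of elements that have it. Let $i$ be a link with return port $j$, at an element with view $t$. Its \emph{class} is $(i,\,t|_{n-1},\,j,\,t/i)$. The return port then has the \emph{reverse} class $(j,\,t/i,\,i,\,t|_{n-1})$. Because of the signs, no class is its own reverse. A class and its reverse occur equally often in $\Mm$. They are \emph{tight} if they occur finitely often, and \emph{loose} otherwise. We apply these words to links as well. An infinite view has only loose links, and each loose class occurs in some infinite view.

A set of elements with finite views is \emph{balanced} if each tight class occurs in it as often as its reverse. The set of all elements with finite views is finite and balanced. Partition it into minimal nonempty balanced sets, called \emph{groups}.

In terms of the number of elements of each view, being balanced is a homogeneous linear system with at most $\tau$ unknowns and coefficients in $\{-1,0,1\}$. Each minimal nonzero solution of such a system over $\mathbb N$ has coordinate sum at most $(1+\tau)^\tau$ \cite{Pottier}. So each group has at most $\beta$ elements.

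Let $P$ be the set of views that occur in groups without kings. A finite view outside $P$ belongs to at most $|K|\beta\le f(\|K\|)$ elements. By Lemma~\ref{lem:kings},
\begin{equation}\label{eq:below}
\text{for each $v\notin K$, some $t\le\vw(v)$ is infinite or belongs to $P$.}
\end{equation}

We now build finite \emph{blocks}. Each vertex $u$ of a block is labelled with a view $\ell(u)$ that occurs in $\Mm$. The label determines the tile of $u$ and the classes of its links.

\paragraph{The block $B$.} Take at most $\tau$ groups without kings that together contain all views in $P$. Create a vertex for each of their elements, labelled with its view. By balance, the tight links can be paired up into mutual links, each class with its reverse. We regard a mutual link as one edge, oriented by its signs. This gives a multigraph with edge set $E$.

Let $B$ be a finite cover of this multigraph, with labels and ports lifted, that has no cycle of length at most $n$. The standard construction gives one of elementary size. Each generator of the free group on $E$ acts as a partial injection on the ball of radius $n$; extend it to a permutation. No nonempty reduced word of length at most $n$ acts trivially. Take the product of the multigraph with the resulting permutation group, each edge acting by its generator.

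\paragraph{The root block.} Let the \emph{core} $C$ consist of the constants of $\Dd$ and of all groups that contain a king or a constant of $\Dd$. Then $K\subseteq C$ and $|C|\le(|K|+2|\Dd|)\beta$. Label the elements of $C$ with their views, and keep all ports of $\Mm$ that lead from $C$ to $C$.

The remaining tight links of $C$ can be paired up, each class with its reverse, because $C$ contains only whole groups. In $\Mm$, each of these links leads to an element outside $C$ with a finite view, which is thus in $P$. Hence its class and the reverse class occur in $B$.

For each pair, say port $i$ of $u$ and port $j$ of $u'$, add a fresh copy of $B$. In this copy, cut a mutual link between port $i$ of some $z$ and port $j$ of some $z'$ with the same respective classes. Then join $u$ with $z'$, and $z$ with $u'$, by mutual links on these ports. A path that enters the copy by one of these two links and leaves by the other has more than $n$ edges.

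\paragraph{Singleton blocks.} For each infinite view there is a block with one vertex, labelled with this view.

\medskip
All tight links are now assigned. A pointer $i$ of $u$ is \emph{royal} if $\ell(u)$ has a mark at the word $i$. It will always lead to that king, in the root block. All other unassigned ports are \emph{open}. For each open port $i$ of a vertex $u$ we choose a \emph{successor}, in $B$ or in a singleton block.
\begin{itemize}
\item For a loose link, take a singleton block whose view has a link of the reverse class.
\item For a pointer, take $v$ in $\Mm$ with view $\ell(u)$. Then $v\cdot i\notin K$. By \eqref{eq:below}, we can take a vertex whose label is $\le\vw(v\cdot i)$.
\end{itemize}
In every case, if port $i$ of $u$ leads to $u'$ or has successor $u'$, then
\begin{equation}\label{eq:step}
\ell(u')|_{n-1}\le\ell(u)/i .
\end{equation}

\subsubsection*{Assembling the certificate}

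A \emph{route} is a sequence $\gamma_1\cdots\gamma_k$ of open ports, where $\gamma_1$ lies in the root block and $\gamma_{j+1}$ lies in the block of the successor of $\gamma_j$. Let $U$ contain the root block for the empty route and, for each nonempty route, a copy of the block of the successor of its last port. The open port $\gamma$ in the copy for $\rho$ leads to its successor in the copy for $\rho\gamma$. Apart from royal pointers, $U$ is a tree of blocks.

Call two routes equivalent if they are equal, or if both have length at least $2n$, their lengths agree modulo $n+1$, and their last $n$ ports agree. Equivalent routes end in the same block and stay equivalent when extended by a port. Let $N$ be the quotient of $U$, with one copy of a block per equivalence class. The blocks have at most $e(\kappa)(|\Dd|+1)$ vertices and ports in total, for an elementary $e$. So $N$ has the size claimed in Proposition~\ref{prop:small}. Declare the copies of singleton blocks soft, and all other vertices hard.

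Conditions (G1) and (G2) hold in $N$, because by \eqref{eq:step} each port joins two tiles that it also joins in $\Mm$. Condition (G3) holds because views of kings are neither infinite nor in $P$. Since $\Mm$ is a countermodel, the type of an element with an infinite view contains no nominal and no concept from $\Sigma$. This gives (C1). Open links lead to soft vertices, all links of soft vertices are open, and all other links are mutual. This gives (C2). As the ports inside $C$ were kept, $N$ supports $\Dd$. It remains to show that $Q$ has no match.

\begin{lemma}\label{lem:local}
Let $X$ be a set of at most $n$ vertices of $N$ that is connected by ports other than royal pointers. There is a map $h$ from $X$ to $\Mm$ such that:
\begin{enumerate}
\item[(a)] $h(u)=u$ for $u\in X\cap C$;
\item[(b)] $\ell(u)|_1\le\vw(h(u))|_1$ for $u\in X$;
\item[(c)] $h(u\cdot i)=h(u)\cdot i$ whenever $u,\,u\cdot i\in X$ and port $i$ of $u$ is not a royal pointer.
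\end{enumerate}
\end{lemma}

\begin{proof}
Throughout the proof, ignore royal pointers. We first prove the statement for $U$ in place of $N$.

Contract $X\cap C$ to one vertex and delete the edges inside $C$. The result is a tree. Indeed, a cycle in it would have at most $n$ edges. It cannot use an open port, since each open port is a bridge that separates a subtree of blocks from $C$. It cannot lie inside a copy of $B$, nor pass from $C$ through a copy of $B$ back to $C$, as it is too short.

Root the tree at the contracted vertex. If $X\cap C=\emptyset$, root it at a vertex $u_0$ in the block nearest to the root block. Each tree edge is then a port of its upper end, because a mutual link is a port of both ends and open ports point away from the root block.

Let $h$ be the identity on $X\cap C$; in the second case, let $h(u_0)$ be any element with view $\ell(u_0)$. Extend $h$ down the tree by $h(u\cdot i)=h(u)\cdot i$. By \eqref{eq:step} and induction, this is well defined, and a vertex $u$ at depth $j$ satisfies
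\[\ell(u)|_{n-j}\le\vw(h(u))|_{n-j}.\]
As $j<n$, we get (b). Condition (c) holds for the downward ports by definition, for their return ports because the links of $\Mm$ are mutual, and for ports inside $C$ because these are ports of $\Mm$.

Now let $X$ lie in $N$. It suffices to map $X$ to $U$, preserving labels and ports and fixing the vertices of the root block. Consider the directed graph whose nodes are the equivalence classes of routes met by $X$, and whose edges are given by the open ports inside $X$. It is connected and has at most $n$ nodes.

Suppose that some node contains a route of length at most $n$. By induction on the distance from that node, every node is a single route of length less than $2n$. So $X$ is already a part of $U$.

Otherwise, each node has well-defined last $n$ ports. Each edge increases the length by one modulo $n+1$, so each simple cycle has as many forward as backward edges. Hence the nodes can be given heights in $\{1,\dots,n\}$ that increase by one along each edge. For a node $\nu$ of height $j$, let $w_\nu$ consist of its last $j$ ports. An edge from $\nu$ to $\nu'$ given by $\gamma$ satisfies $w_{\nu'}=w_\nu\gamma$. By connectivity, all $w_\nu$ begin with the same port $\gamma_0$. Choose $\rho$ such that $\rho\gamma_0$ is a route, and map the block copy for $\nu$ to the block copy for $\rho w_\nu$ in $U$.
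\end{proof}

Suppose that a disjunct of $Q$ has a match in $\inst N\cup\Dd$, with image $Y$. Split $Y$ into components connected by ports other than royal pointers. Let $h$ be the union of the maps that Lemma~\ref{lem:local} gives for these components. By (b), $h$ preserves tiles. By (c), it preserves the ports inside $Y$ other than royal pointers. If $u\cdot i=k$ is a royal pointer inside $Y$, then $h(u)\cdot i=k$ by (b) and $h(k)=k$ by (a), so this port is preserved too. The atoms of $\Dd$ are preserved by (a).

Thus $h$ turns the match into a match in $\Mm$, a contradiction. So $N$ is a certificate, and Proposition~\ref{prop:small} is proved.

\subsection{Mixed entailment: the lower bound}\label{sec:lower}

We reduce from deterministic two-counter machines that start with zero counters and never decrement a zero counter. We assume that only the accepting state has no transitions.

\begin{proposition}\label{prop:hard}
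Given such a machine and $k\ge3$ in unary, one can compute in polynomial time an \dl{ALCOIF} ontology $\Oo$ and a Boolean CQ $q$ such that, for $L=F_{k-1}(1)$:
\begin{enumerate}
\item if the machine accepts within $L$ steps, then $q$ holds in all models of $\Oo$;
\item otherwise, $q$ fails in some finite model of $\Oo$;
\item every model of $\Oo$ extends to a model of $\Oo$ that satisfies $q$.
\end{enumerate}
\end{proposition}

Note that $L=F_{k-2}(F_{k-2}(1))\ge F_\omega(k-3)$. Two-counter machines simulate Turing machines with elementary overhead \cite{Minsky}. So every problem in \Ack{} reduces to acceptance within $L$ steps, with the input built into the machine and $k$ primitive recursive in its length. This gives \Ack-hardness in Theorem~\ref{thm:omqa}, for all three semantics at once.

We first construct a UCQ, whose disjuncts we call \emph{forbidden patterns}. Patterns are positive, so they can force two elements to be equal only if distinct elements satisfy some positive formula. We build a chain in which each element is labelled with $k$ earlier elements. Once the order on an initial segment is stored explicitly, it tells apart the labels of a longer segment, and this allows us to store more of the order.

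\subsubsection*{A fast-growing counter}

Define labels $\lambda(a)=(\lambda_1(a),\dots,\lambda_k(a))\in\mathbb N^k$, starting from $\lambda(0)=(1,0,\dots,0,1)$. If $\lambda_i(a)$ is the last nonzero digit of $\lambda(a)$, let
\[\lambda(a+1)=\big(\lambda_1(a),\dots,\lambda_{i-1}(a),\ \lambda_i(a)-1,\ a,\dots,a\big).\]
Thus $\lambda(1)=(1,0,\dots,0)$ and $\lambda(2)=(0,1,\dots,1)$. The labels decrease lexicographically, and the digits of $\lambda(a)$ are at most $\max(1,a-1)$.

Under this rule, a label $(\bar u,b,0^j)$ with $b>0$ at time $a$ becomes $(\bar u,b-1,0^j)$ at time $F_j(a)$. This is clear for $j=0$. For the inductive step, note that at time $a$ the labels $(\bar u,b,0^{j+1})$ and $(\bar u,b-1,a+1,0^j)$ have the same successor, and apply the hypothesis $a+1$ times. So the sequence ends with $\lambda(L)=(0,\dots,0)$.

\subsubsection*{The ontology and the patterns}

We use constants $o_0,o_1$ and functional roles $\mn{s},\mn{c}_1,\dots,\mn{c}_k,\mn{lo},\mn{hi},\mn{nx}$. The role $\mn{s}^-$ is also functional. The axioms are, for $1\le i\le k$ and $a\in\{0,1\}$:
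\begin{gather*}
\mn{Big}\equiv\mn{Num}\sqcap\neg\{o_0\}\sqcap\neg\{o_1\},\qquad \mn{Big}\ISA\exists\mn{c}_1.\{o_0\},\\
\mn{Dec}_i\equiv\mn{Num}\sqcap\neg\exists\mn{c}_i.\{o_0\}\sqcap\exists\mn{c}_{i+1}.\{o_0\}\sqcap\dots\sqcap\exists\mn{c}_k.\{o_0\},\qquad \mn{Dec}_i\ISA\exists\mn{s}.\mn{Num},\\
\{o_a\}\ISA\mn{Num}\sqcap\exists\mn{c}_i.\{o_{\lambda_i(a)}\},\qquad
\{o_0\}\ISA\exists\mn{s}.\{o_1\}\sqcap\neg\exists\mn{s}^-.\top,\qquad
\{o_1\}\ISA\exists\mn{hi}^-.\exists\mn{lo}.\{o_1\},\\
\mn{Num}\ISA\exists\mn{c}_i.\mn{Num}\sqcap\exists\mn{hi}^-.\mn{Diag},\qquad
\mn{Num}\sqcap\neg\{o_0\}\ISA\exists\mn{s}^-.\mn{Num},\\
\mn{Diag}\ISA\mn{Pair},\qquad \mn{Pair}\ISA\exists\mn{lo}.\mn{Num}\sqcap\exists\mn{hi}.\mn{Num},\qquad
\mn{Pair}\sqcap\neg\exists\mn{lo}.\{o_0\}\ISA\exists\mn{nx}.\mn{Pair}.
\end{gather*}
We write functional roles as partial functions, and call $\mn{c}_i(x)$ the $i$-th digit of $x$. An atomic formula that contains a term asserts that the term is defined. Define the positive existential formulas
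\begin{align*}
x\lhd y&\ :=\ \exists p\ \big(\mn{lo}(p)=\mn{s}(x)\wedge\mn{hi}(p)=y\big),\\
x\prec_j y&\ :=\ \textstyle\bigvee_{i\le j}\big(\mn{c}_i(y)\lhd\mn{c}_i(x)\wedge\bigwedge_{l<i}\mn{c}_l(x)=\mn{c}_l(y)\big),\\
x\preceq_j y&\ :=\ \textstyle x\prec_j y\ \vee\ \bigwedge_{l\le j}\mn{c}_l(x)=\mn{c}_l(y),\\
x\apart y&\ :=\ x\prec_k y\ \vee\ y\prec_k x .
\end{align*}
The forbidden patterns are the existential closures of the following formulas.
\begin{enumerate}
\item[(P1)] $\mn{Big}(x)\wedge x\preceq_{l}\mn{c}_{l+1}(x)$, for $1\le l<k$.
\item[(P2)] $\mn{s}(x)\preceq_k x$.
\item[(P3)] $\mn{Dec}_i(x)\wedge\mn{c}_l(\mn{s}(x))\apart\theta$, for all $i,l$, where $\theta$ is $\mn{c}_l(x)$ if $l<i$, is $\mn{s}^-(\mn{c}_i(x))$ if $l=i$, and is $x$ if $l>i$.
\item[(P4)] $\mn{Diag}(p)\wedge\mn{lo}(p)\apart\mn{hi}(p)$;\quad $\mn{hi}(\mn{nx}(p))\apart\mn{hi}(p)$;\quad $\mn{lo}(\mn{nx}(p))\apart\mn{s}^-(\mn{lo}(p))$.
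\end{enumerate}
Expanding the terms and eliminating equalities gives a UCQ of polynomial size.

The \emph{standard model} has $\mn{Num}=\{0,\dots,L\}$, with $o_0=0$, $o_1=1$, $\mn{s}(a)=a+1$ and $\mn{c}_i(a)=\lambda_i(a)$. Its other elements are the pairs $(a,b)$ with $a\le b\le L$, which form $\mn{Pair}$. Here $\mn{lo}$ and $\mn{hi}$ are the projections, $\mn{Diag}$ is the diagonal, and $\mn{nx}(a,b)=(a-1,b)$.

In this model $\lhd$ is the order on $\mn{Num}$ and $\#$ is inequality on $\mn{Num}$, so (P2)--(P4) have no match. For (P1), let $x\ge2$, and let $a\to a+1\le x$ be the last step that reset digit $l+1$. It exists, because the step $1\to2$ is such a step. It decreased one of the first $l$ digits, and $\lambda_{l+1}(x)\le a$. So on the first $l$ digits, the label of $\mn{c}_{l+1}(x)$ is lexicographically at least $\lambda(a)$, and hence strictly greater than $\lambda(x)$. Thus (P1) has no match either.

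\begin{lemma}\label{lem:rigid}
In every model that avoids (P1)--(P4), $\mn{Num}$ is an $\mn{s}$-path $e_0,\dots,e_L$ with $e_0=o_0$, and $x\apart y$ holds for all distinct $x,y\in\mn{Num}$.
\end{lemma}

\begin{proof}
Let $e_a=\mn{s}^a(o_0)$, where defined. These elements are distinct, since $\mn{s}$ is injective and $o_0$ has no predecessor. Say that $z$ is \emph{past $a$ at position $i$} if $\mn{c}_l(z)=e_{\lambda_l(a)}$ for all $l<i$, and $\mn{c}_i(z)=e_b$ for some $b<\lambda_i(a)$. We prove by induction on $t=1,\dots,L$ that $e_0,\dots,e_t$ exist in $\mn{Num}$ and:
\begin{enumerate}
\item[(I1)] $\mn{c}_i(e_a)=e_{\lambda_i(a)}$ for all $a\le t$ and all $i$;
\item[(I2)] every element of $W_t=\mn{Num}\setminus\{e_0,\dots,e_t\}$ is past $t$ at some position;
\item[(I3)] $e_a\lhd e_b$ for all $a<b\le t$.
\end{enumerate}
We will use the following consequence:
\begin{enumerate}
\item[(S)] if $a\le t$, $z\in\mn{Num}$ and $z\ne e_a$, then $z\apart e_a$.
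\end{enumerate}
Indeed, if $z=e_b$ with $b\le t$, compare the two labels at their first difference. Otherwise $z$ is past $t$, and hence past $a$, because the labels decrease. In both cases $\lhd$ is applied only to elements with index at most $\max(1,t-1)$. So (S) for $t$ needs (I3) only up to this index.

For $t=1$, the three statements follow directly from the axioms. Assume them for some $t<L$, and let $\lambda_i(t)$ be the last nonzero digit of $\lambda(t)$.

\emph{Proof of (I1).} We have $e_t\in\mn{Dec}_i$, so $e_{t+1}$ exists in $\mn{Num}$. Its digits are in $\mn{Num}$. For $x=e_t$, the term $\theta$ in (P3) denotes $e_{\lambda_l(t+1)}$, whose index is at most $t$. By (S) and (P3), $\mn{c}_l(e_{t+1})$ equals this element.

\emph{Proof of (I2).} We show for $l=i,\dots,k$:
\begin{enumerate}
\item[$(*_l)$] each $z\in W_t$ has the same first $l$ digits as $e_{t+1}$, or is past $t+1$ at a position at most $l$.
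\end{enumerate}
An element past $t$ is so at a position at most $i$, because the later digits of $\lambda(t)$ are zero. As $\lambda(t+1)$ agrees with $\lambda(t)$ before position $i$ and $\lambda_i(t+1)=\lambda_i(t)-1$, this gives $(*_i)$. Next, $(*_l)$ and (I3) imply:
\begin{equation}\label{eq:first}
\text{if $z$ has the same first $l$ digits as $e_{t+1}$, then $z\preceq_l w$ for all $w\in W_t$.}
\end{equation}
Let $l<k$, and let $z\in W_t$ have the same first $l$ digits as $e_{t+1}$. Then $z\in\mn{Big}$, so $\mn{c}_{l+1}(z)\notin W_t$ by \eqref{eq:first} and (P1). Hence $\mn{c}_{l+1}(z)=e_b$ for some $b\le t=\lambda_{l+1}(t+1)$. This proves $(*_{l+1})$.

Finally, let $z\in W_t$ have the same $k$ digits as $e_{t+1}$. It has a predecessor in $\mn{Num}$, which is not in $W_t$ by \eqref{eq:first} and (P2). So $z=e_{t+1}$. Together with $(*_k)$, this is (I2) for $t+1$.

\emph{Proof of (I3).} We now have (S) for $t+1$. Take $p\in\mn{Diag}$ with $\mn{hi}(p)=e_{t+1}$. By (S) and (P4), $\mn{lo}(p)=e_{t+1}$. Following $\mn{nx}$ from $p$, and using (S) and (P4) at each step, we meet elements with $\mn{hi}$ equal to $e_{t+1}$ and $\mn{lo}$ equal to $e_t,\dots,e_0$ in turn. So $e_a\lhd e_{t+1}$ for all $a\le t$.

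This completes the induction. Nothing is past $L$, so $W_L=\emptyset$, and (S) gives the claim about $\#$.
\end{proof}

\subsubsection*{Simulating the machine}

Add a concept name $S_\sigma$ for each state $\sigma$, and functional roles $\mn{r}_1,\mn{r}_2$ for the counters. Add the axioms
\[\mn{Num}\ISA\exists\mn{r}_1.\mn{Num}\sqcap\exists\mn{r}_2.\mn{Num},\qquad
\{o_0\}\ISA S_{\mathrm{init}}\sqcap\exists\mn{r}_1.\{o_0\}\sqcap\exists\mn{r}_2.\{o_0\}.\]
Consider a transition that, in state $\sigma$ and for given outcomes of the two zero tests, moves to $\sigma'$ and adds $\delta_j\in\{-1,0,1\}$ to counter $j$. Define a fresh concept name $E$ as the conjunction of $\mn{Num}$, $S_\sigma$, and $\exists\mn{r}_j.\{o_0\}$ or its negation for $j=1,2$, according to the outcomes. Add $E\ISA\forall\mn{s}.S_{\sigma'}$, and forbid
\[E(x)\wedge\mn{r}_j(\mn{s}(x))\apart\mn{s}^{\delta_j}(\mn{r}_j(x))\qquad(j=1,2).\]
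Finally, forbid $S_{\mathrm{accept}}(x)$.

After $a$ steps the counters are at most $a$. By Lemma~\ref{lem:rigid} and induction on $a\le L$, in every model that avoids all patterns, $e_a$ carries the state and the counter values of the machine at time $a$. So no such model exists if the machine accepts within $L$ steps. Otherwise, the standard model decorated with the run is a finite model that avoids all patterns.

Proposition~\ref{prop:hard} now follows from the next lemma, proved in Appendix~\ref{app:lower}.

\begin{lemma}\label{lem:cq}
Given an \dl{ALCOIF} ontology $\Oo$ and a Boolean UCQ $Q$, one can compute in polynomial time an \dl{ALCOIF} ontology $\Oo'$ and a Boolean CQ $q$ with the following properties. If $\Oo$ entails $Q$, then $\Oo'$ entails $q$. If $Q$ fails in a finite model of $\Oo$, then $q$ fails in a finite model of $\Oo'$. Every model of $\Oo'$ extends to a model of $\Oo'$ that satisfies $q$.
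\end{lemma}

\section{Related Work}

\subsubsection*{Nominals, Inverses, and Counting}
Rudolph and Glimm \cite{RG} proved that unrestricted UCQ entailment is decidable for $\dl{ALCHOIQ}b$. They replace the parts of a countermodel that create implicit constants by better-behaved parts, obtained in an infinite limit. The idea of redirecting edges to a homomorphically weaker substitute is theirs. Lemma~\ref{lem:kings} finds the substitutes inside the given model, which is what yields a bound and covers finite models. Glimm, Kazakov and Lutz \cite{GKL} obtained their lower bound by using the query to compare counter values, and so to identify elements. Section~\ref{sec:lower} applies this idea recursively, with counters whose digits are elements of the chain under construction.

\subsubsection*{Finite and Mixed Entailment}
Pratt-Hartmann \cite{PH09} decided finite and unrestricted CQ entailment for the guarded two-variable fragment with counting, with \textsc{coNP} data complexity. That logic has no nominals. Finite entailment is undecidable for \dl{SHOIF} \cite{Rudolph16}, and decidable for \dl{SOI}, \dl{SOF} and \dl{SIF} \cite{GIM}. Mixed entailment was introduced in \cite{focusing}, and was recently solved for the logic \dl{S} \cite{partial}.

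\subsubsection*{Model Constructions}
Tiles, the distinction between links and pointers, and the use of linear constraints go back to \cite{PH05,LST}; see also \cite{focusing}. Removing short cycles by exchanging edges between copies appears in \cite{PH09}, and covers of large girth in \cite{Otto}. Folding a tree by remembering a bounded history follows Rosati \cite{Rosati}. Lemma~\ref{lem:kings} is akin to the sunflower lemma, and its growth estimate is a simple length function argument in the style of \cite{FFSS}. Our counter resembles the Hardy computations used in \cite{Schnoebelen}.

\subsubsection*{Query Emptiness}
Query emptiness is undecidable for \dl{ALCF} \cite{BBLW}. Our undecidability proof for fixed predicates is a variant of that result, and detects defects in a grid with a marker, as in \cite{focusing}. We include it to delimit Theorem~\ref{thm:focus}.

\section{Discussion}

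We have determined the complexity of recognizing focusing solutions for \dl{ALCHOIF} and \dl{ALCHOIQ}, together with that of the three forms of CQ entailment. The high complexity comes from the ontology and the query, not from the data: the number of kings in Lemma~\ref{lem:kings} does not depend on the database. The unique name assumption is not essential for Theorem~\ref{thm:omqa}. Without it, the algorithm guesses which constants coincide, and the reduction asserts that its nominals are distinct.

Transitive roles are outside the scope of our method, because Lemma~\ref{lem:local} relies on matches being local. In particular, we do not settle finite entailment for \dl{SOIF}, left open in \cite{GIM}. It would also be useful to find natural restrictions on the use of nominals that keep the number of kings elementary.

\appendix

\section{Missing Proofs of Section~\ref{sec:recognition}}\label{app:undec}

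\begin{proof}[Proof of the undecidability claims of Theorem~\ref{thm:focus}]
The domino systems that tile some torus are recursively inseparable from those that do not tile the plane \cite{GK}. Given a domino system, let $\Oo_0$ be an \dl{ALC} ontology stating that $\mn{Cell}\ISA\exists h.\mn{Cell}\sqcap\exists v.\mn{Cell}$, that each cell carries exactly one domino, and that cells joined by $h$ or $v$ carry matching dominoes.

Call a model \emph{commuting} if it has a cell and, whenever cells $x,y,z$ satisfy $h(x,y)$ and $v(y,z)$, some cell $y'$ satisfies $v(x,y')$ and $h(y',z)$. In a commuting model, a path of $j$ horizontal and then $j$ vertical edges through cells can be completed to a tiled square, for every $j$. So the plane can be tiled. It thus suffices to construct a configuration that is not a focusing solution if some torus can be tiled, and is one if no commuting model exists.

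\emph{Fixed predicates.} Add to $\Oo_0$ the axioms $\mn{func}(h)$, $\mn{func}(v)$ and
\[\mn{Cell}\ISA Z\sqcup\exists u.(\mn{Cell}\sqcap\exists h.\exists v.Y\sqcap\exists v.\exists h.\neg Y).\]
Let $\Sigma=\{\mn{Cell},h,v\}$, close $\mn{Cell}$, and fix $Z$. There is a model with $Z$ empty, so fixing $Z$ makes it empty.

Let $\Ii$ be a torus that can be tiled. Then $\mn{CL}(\Ii)\neq\emptyset$. In each member of $\mn{CL}(\Ii)$, the cells and their $h$- and $v$-successors are those of $\Ii$, so all cells are in $Z$. Hence condition (1) fails.

Now suppose that no commuting model exists, and let $\Jj\in\mn{CL}(\Ii)$ for some $\Ii$. Either $\Jj$ has no cells, or it has a cell $x$ with $v(h(x))\ne h(v(x))$. In the latter case, reinterpret $Y$ as $\{v(h(x))\}$ and $u$ as $\mn{Cell}\times\{x\}$. In both cases $Z$ can then be made empty, so condition (1) holds.

\emph{Closed CQs.} Add to $\Oo_0$ the axioms
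\begin{gather*}
\{o\}\ISA\mn{Cell},\qquad \{d\}\ISA\neg\mn{Cell},\qquad \mn{Cell}\ISA A\sqcap\exists v.\{d\}\sqcap\exists h^-.\{d\},\\
A\ISA\mn{Cell}\sqcup\{d\},\qquad Z\equiv A\sqcap\{d\}.
\end{gather*}
Let $\Sigma=\{\mn{Cell},h,v,A\}$ and let $Z(x)$ be determined. Close $\mn{Cell}$, $h$, $v$ and the query
\[q(x,z)=\exists y,y'\ \ \mn{Cell}(x)\wedge\mn{Cell}(y)\wedge\mn{Cell}(z)\wedge h(x,y)\wedge v(y,z)\wedge v(x,y')\wedge A(y')\wedge h(y',z).\]
In a model with $A(d)$, the query $q$ returns all pairs joined by an $hv$-path through cells. In a model without $A(d)$, it returns those that are also joined by a $vh$-path through cells.

If two members of some $\mn{MOD}(\Ii)$ differ on $Z$, then exactly one of them contains $A(d)$. They agree on $\mn{Cell}$, $h$, $v$ and $q$, so they are commuting. Conversely, take a torus that can be tiled and contains $o$. Add $A(x)$, $v(x,d)$ and $h(d,x)$ for all its cells $x$. The resulting database $\Ii$ has members of $\mn{MOD}(\Ii)$ with and without $Z(d)$.
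\end{proof}

\section{Missing Proofs of Section~\ref{sec:upper}}\label{app:upper}

\begin{proof}[Proof of Lemma~\ref{lem:ports}]
(a) The Boolean axioms, nominals, role inclusions and existential axioms are satisfied by the definition of tiles, (G1), (G3) and the closure of $\Dd$. Consider an axiom $A\ISA{\le}k\,r.B$ and an atom $r(v,u)$, with $v$ in $A$ and $u$ in $B$. This atom is not idle, so it lies in $\inst G$. If it comes from a port of $u$, then by (T3) that port is a link. The link is mutual, so the atom also comes from a port of $v$. Hence every such atom comes from the set $R_0$ of $v$ or from a port of $v$, and (T2) gives the bound.

(b) For each element $v$, choose a witness for each existential axiom that applies to $v$. Let $R(v,u)$ be the set of roles of $\Oo$ that hold from $v$ to $u$. Call $u\neq v$ a \emph{target} of $v$ if $u$ is a chosen witness of $v$, or if the triple formed by the type of $v$, the set $R(v,u)$ and the type of $u$ is counted. There are at most $m$ targets.

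Give $v$ the set $R_0=R(v,v)$, and one port with role set $R(v,u)$ for each target $u$. The port is a link if $v$ is also a target of $u$, and a pointer otherwise. Give opposite signs to the two ends of each link. Conditions (T1)--(T3) and (G1)--(G3) are immediate, and all links are mutual. If an atom $r(a,b)$ of $\Dd$ with $a\ne b$ is not idle, then one of $a,b$ is a target of the other, so the atom is in $\inst G$. Concept atoms and loops are in $\inst G$ by construction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sound}]
We unravel the soft part of the certificate $G$. Start with the hard vertices, each regarded as its own copy, and the ports between them. Repeatedly, and fairly, take an unassigned port $i$ of a copy $v'$ of a vertex $v$.
\begin{itemize}
\item If $v\cdot i$ is hard, let the port lead to $v\cdot i$. In this case $v$ is soft, so the port is a pointer by (C2).
\item If $v\cdot i$ is soft, let the port lead to a fresh copy of $v\cdot i$. If the port is a link, let the return port of that copy lead back to $v'$.
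\end{itemize}
By (G2) and (C1), the limit $G'$ is a port graph that supports $\Dd$, and all its links are mutual. By Lemma~\ref{lem:ports}(a), $\inst{G'}\cup\Dd$ is a model of $\Oo$. The concepts of $\Sigma$ hold only at hard vertices, so they are finite. Mapping copies to originals is a homomorphism to $\inst G\cup\Dd$, so $Q$ has no match.
\end{proof}

\section{Missing Proofs of Section~\ref{sec:lower}}\label{app:lower}

\begin{proof}[Proof of Lemma~\ref{lem:cq}]
We use the familiar device of dummy matches. Let $Q=\bigvee_{j=1}^p\exists\bar x_j\,\varphi_j(\bar x_j)$, with disjoint nonempty tuples $\bar x_j$. Take a fresh concept name $\mn{Real}$. Keep the functionality assertions of $\Oo$, and replace every other inclusion $C\ISA C'$ by $\mn{Real}\sqcap C\ISA C'$. Add $\{c\}\ISA\mn{Real}$ for each nominal of $\Oo$. Add $\mn{Real}\ISA\forall r.\mn{Real}\sqcap\forall r^-.\mn{Real}$ for each role name of $\Oo$ and $Q$.

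Take fresh constants $d,a_1,\dots,a_p$ and fresh roles $\mn{sel}_1,\dots,\mn{sel}_p$. For all concept names $A$ and role names $r$ of $Q$, and all $j$ and $i\neq j$, add
\[\{d\}\ISA A,\qquad\{d\}\ISA\exists r.\{d\},\qquad\mn{Real}\ISA\exists\mn{sel}_j^-.\{a_j\},\qquad\{a_i\}\ISA\exists\mn{sel}_j.\{d\}.\]
This is $\Oo'$. Let
\[q=\exists u\,\exists\bar x_1\cdots\exists\bar x_p\ \bigwedge_{j=1}^p\Big(\varphi_j(\bar x_j)\wedge\bigwedge_{x\in\bar x_j}\mn{sel}_j(u,x)\Big).\]

In a model of $\Oo'$, the restriction to $\mn{Real}$ is a model of $\Oo$. If it has a match of $\varphi_j$, we obtain a match of $q$ by sending $u$ to $a_j$ and all remaining variables to $d$.

Conversely, take a finite model of $\Oo$ without a match of $Q$, and declare its elements real. Add $d,a_1,\dots,a_p$ as new elements, with only the atoms required above. This is a finite model of $\Oo'$; the loops at $d$ respect functionality. A match of $q$ would send $u$ to some $a_j$, and then $\bar x_j$ to real elements, which is impossible.

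Finally, adding the atom $\mn{sel}_1(a_1,d)$ to any model of $\Oo'$ gives a model that satisfies $q$.
\end{proof}

\end{document}
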